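\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=magenta]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Th}{Theorem}
\renewcommand{\theTh}{\Alph{Th}}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}

\title[A Riemannian Kan--Thurston theorem]{A Kan--Thurston theorem for Riemannian manifolds of nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Kan--Thurston theorem says that asphericity places no restriction on homology. We prove the same for nonpositive sectional curvature: in all degrees for compact Riemannian manifolds with convex boundary, and in any prescribed range of degrees for closed ones. We also construct a closed nonpositively curved integral homology $n$-sphere for every $n\ge 3$ with $n\not\equiv 2\pmod 4$. The manifolds are assembled by polyhedral products from a few explicit pieces of dimension at most five. The last section gives a consequence for finitely presented groups.
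\end{abstract}


\section{Introduction}

A map is called \emph{acyclic} if it induces an isomorphism in homology with every local coefficient system on its target. Kan and Thurston \cite{KT} proved that every connected CW-complex $X$ receives an acyclic map from an aspherical space. Leary \cite{Le} showed that, when $X$ is finite, this space may be taken to be a finite locally CAT(0) cube complex.

The corresponding problem for Riemannian manifolds asks which homology is compatible with nonpositive sectional curvature. It does not reduce to smoothing Leary's complexes, since even a locally CAT(0) manifold may have no Riemannian smoothing \cite{DJL}. Hyperbolisation \cite{G2,DJ}, in the Riemannian form due to Ontaneda \cite{O}, gives closed negatively curved manifolds whose homology surjects onto that of $X$. However, it also creates a large kernel.

The basic test case is the sphere. Flat \emph{rational} homology spheres exist in every odd dimension \cite{Sz}, and Luo \cite{Lu} found aspherical rational homology $4$-spheres. Ratcliffe and Tschantz \cite{RT} answered a question of Thurston by constructing aspherical \emph{integral} homology $4$-spheres, which carry metrics of nonpositive curvature. For the question in higher dimensions see \cite[Section 12]{Le} and \cite[Section 5]{LMR}. We know of no published integral example of dimension greater than four.

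This paper treats both the general problem and the test case. All metrics are smooth, curvature means sectional curvature, and homology is integral unless coefficients are shown. Our first theorem is the Riemannian form of the Kan--Thurston theorem.

\begin{Th}\label{main}
Let $X$ be a finite connected CW-complex.
\begin{enumerate}
\item There is a compact Riemannian manifold $Q$ of nonpositive curvature with convex boundary, and an acyclic map $Q\to X$.
\item For every $d\ge0$ there is a closed connected Riemannian manifold $M$ of nonpositive curvature, and a map $M\to X$ which induces an isomorphism on $H_j(-;\LL)$ for all $j\le d$ and all local coefficient systems $\LL$ on $X$.
\end{enumerate}
\end{Th}

Poincar\'e duality shows that the bound on the degree in (2) cannot be dropped. For spheres we control all degrees.

\begin{Th}\label{spheres}
Let $n\ge3$ and $n\not\equiv2\pmod4$. Then there is a closed Riemannian $n$-manifold of nonpositive curvature with the integral homology of $S^n$.
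\end{Th}

Hopf's conjecture predicts that $(-1)^{n/2}\chi(M)\ge0$ for every closed nonpositively curved manifold $M$ of even dimension $n$. A homology sphere of dimension $n\equiv2\pmod4$ would violate this inequality. Thus Theorem \ref{spheres} covers every dimension that the conjecture permits. We do not decide the remaining dimensions, and we obtain nothing for strictly negative curvature.

Theorem \ref{main} has the following consequence for groups.

\begin{Th}\label{application}
Let $d\ge1$, and let $G$ be a group which has a classifying space with finite $(d+1)$-skeleton. Then there is an extension $1\to K\to\Gamma\to G\to1$ such that $\Gamma$ is the fundamental group of a closed nonpositively curved Riemannian manifold and $H_j(K)=0$ for $1\le j\le d$.
\end{Th}

Our formulation is suggested by the work of Iriye, Kishimoto and Levi \cite{IKL} on polyhedral products $Z_K(\underline X,\underline A)$ \cite{BBCG}. They separate two features of such a space. Its asphericity is governed by the homotopy fibres of the inclusions $A_i\to X_i$, discrete fibres and a flag complex being the model case \cite[Proposition 3.4 and Theorem 4.9]{IKL}. On the other hand, the construction does not notice when a contractible input is exchanged for an acyclic one \cite[Proposition 4.3 and Corollary 4.4]{IKL}. We make a similar exchange in the opposite direction. We replace the discs in a polyhedral product by acyclic manifolds with totally geodesic boundary. The homology is unchanged, and the result is nonpositively curved. The analogues of the two principles that we need are proved in Section \ref{Polyhedral}. Most of the work goes into constructing the acyclic manifolds, and takes place in the following class.

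\begin{definition}\label{block}
A \emph{block} is a compact nonpositively curved Riemannian manifold with corners $Q$, together with a finite family of closed subsets $Q_i$, called its \emph{facets}, which satisfies the following condition. For $q\in Q$ let $S=\{i\mid q\in Q_i\}$. Then a neighbourhood of $q$ is isometric to an open subset of $Z\times[0,\infty)^S$, where $Z$ is a Riemannian manifold without boundary, in such a way that $Q_i$ corresponds to $\{t_i=0\}$ for each $i\in S$.
\end{definition}

Several other ingredients are borrowed. Our metrics on knot exteriors are of the kind introduced by Gromov \cite{G1} and studied by Leeb \cite{Lb}. Cutting codimension two faces off a cube is the $2$-truncation of \cite{BV}. The cyclotomic argument in Lemma \ref{periodic} goes back to Brieskorn \cite{Br}. The block in Lemma \ref{clasp} comes from Thurston's Euclidean orbifold structure on the Borromean rings \cite[Chapter 13]{T}, and we use it much as Daverman and Edwards \cite{DE} use linked doubles. Finally, the induction for Theorem \ref{spheres} is modelled on Gromov's hyperbolisation by reflections \cite{G2,DJ}, and the last step of Theorem \ref{main} on the reflection trick of Davis \cite{D}.

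Section \ref{Blocks} develops the elementary operations on blocks and constructs an acyclic block of dimension four. Section \ref{Polyhedral} deals with polyhedral products. Section \ref{Discs} shows how to remove a corner without changing homology, and contains the main technical results, Propositions \ref{merge} and \ref{WU}. Theorems \ref{main} and \ref{spheres} are deduced in Section \ref{Main}, and Theorem \ref{application} in Section \ref{Groups}.


\section{The class of blocks}
\label{Blocks}

Blocks and their facets may be disconnected, and facets may be empty. We freely split a facet into components, or unite disjoint facets. A block with no facets is a closed nonpositively curved manifold, and a block with one facet has totally geodesic boundary.

Products and rescalings of blocks are blocks. So is each \emph{face} $Q_S=\bigcap_{i\in S}Q_i$. By compactness, the normal exponential map identifies a neighbourhood of $Q_S$ with $Q_S\times[0,\epsilon)^S$ for small $\epsilon$.

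\begin{lemma}\label{glue}
\begin{enumerate}
\item Let $Q$ and $R$ be blocks whose facets have the same index set. Suppose that an isometry $Q_0\to R_0$ carries $Q_0\cap Q_i$ onto $R_0\cap R_i$ for all $i$. Then $Q\cup_{Q_0}R$ is a block with facets $Q_i\cup R_i$, $i\ne0$.
\item Every block is a deformation retract of a compact nonpositively curved manifold with smooth convex boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
The two product collars in (1) form a product $Q_0\times(-\epsilon,\epsilon)$, and the claim follows. For (2), attach a collar $Q_i\times[0,1]$ to each facet in turn. Let $t_i$ be the coordinate on the $i$-th collar, extended by zero. Choose a smooth convex function $\psi$ which vanishes exactly on $(-\infty,0]$. Since $dt_i$ is parallel on the $i$-th collar, $\sum_i\psi(t_i)$ is smooth and convex. Its sublevel set for a small positive value has the required properties.
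\end{proof}

In particular, we may double a block along a facet, or lengthen its collars. We shall need four surfaces.

\begin{lemma}\label{surfaces}
\begin{enumerate}
\item There is a pair of pants $P$ which is a block without corners, and whose boundary circles $c_1,c_2,c_3$ have any three prescribed lengths.
\item There is a pentagon $\Pi$ which is a block, and whose sides have equal length.
\item There is an annulus $\Omega$ which is a block, such that one boundary component is a circle without corners and the other consists of three sides $J_0,J_1,J_2$ of equal length.
\item For each $\delta>0$ there is a rotationally symmetric metric of nonpositive curvature on $[0,\delta]\times S^1$ which is a product near $0$, and agrees with the Euclidean disc of radius $\delta$ near $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The metric $dr^2+\phi(r)^2d\theta^2$ has curvature $-\phi''/\phi$, which is nonpositive when $\phi$ is convex.

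For (1), take a hyperbolic pair of pants with geodesic boundary of the given lengths. On each collar replace $\cosh r$ by one and the same convex function, which is constant near $0$ and equals $\cosh r$ near the end of the collar. All three lengths are multiplied by the same factor, so rescaling restores them.

For (2), arrange five unit squares around a vertex. Near the vertex we have $\phi(r)=5r/4$. Replace this by a convex smoothing of $\max(r+\frac1{16},\,5r/4)$ on $r\ge-\frac1{16}$. This removes the cone point and changes nothing for $r\ge\frac12$.

For (3), take three copies of $\Pi$ and choose a base in each. Glue them cyclically along the sides adjacent to the bases. The three bases form a circle, and the six remaining sides join in pairs to form $J_0,J_1,J_2$.

For (4), choose $\phi$ positive and convex, constant near $0$ and equal to $r$ near $\delta$.
\end{proof}

Let $Q$ be a block and let $C$ be a union of components of $Q_1\cap Q_2$, with product neighbourhood $C\times[0,2\epsilon)^2$. Put $\square=[0,\epsilon]^2$. Let $\Lambda\subset\square$ be the union of the two sides on the coordinate axes, and let $\Lambda'$ be the union of the other two. Write $Q^-$ for the closure of $Q\setminus(C\times\square)$. Rescale $\Pi$ to have sides of length $\epsilon$, and identify two adjacent sides with $\Lambda'$. We call
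$$Q^-\cup_{C\times\Lambda'}(C\times\Pi)$$
the \emph{truncation} of $Q$ along $C$.

\begin{lemma}\label{truncate}
The truncation is a block homeomorphic to $Q$. It has one new facet $C\times[0,\epsilon]$, whose two ends lie in the facets with indices $1$ and $2$. If $C=Q_1\cap Q_2$ and $S$ is a set of old indices, then the face indexed by $S$ is empty when $\{1,2\}\subset S$, and is homeomorphic to $Q_S$ otherwise.
\end{lemma}

\begin{proof}
The operation is the product of $C$ with a modification of the quadrant. Both surfaces are flat near $\Lambda'$. The angles add up to $2\pi$ at $(\epsilon,\epsilon)$, and to $\pi$ at the two ends of $\Lambda'$. So the new surface is smooth, and each axis continues along one side of $\Pi$. The fifth side of $\Pi$ separates the two axes and gives the new facet.
\end{proof}

\begin{corollary}\label{nerve}
For each finite connected CW-complex $X$ there is a block having facets $Q_1,\dots,Q_m$, among others, whose union is homotopy equivalent to $X$.
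\end{corollary}

\begin{proof}
Choose a flag complex $L\simeq X$ with vertices $1,\dots,m$, for instance a barycentric subdivision. Start with the cube $[0,1]^m$ and its facets $Q_i=\{x_i=1\}$. Truncate along $Q_i\cap Q_j$ for each non-edge $\{i,j\}$ of $L$, one after another. By Lemma \ref{truncate} and the flag condition, a non-empty set $S\subset\{1,\dots,m\}$ now indexes a disc if $S\in L$, and the empty set otherwise. The nerve theorem completes the proof.
\end{proof}

We call a block \emph{periodic} if each of its components is a mapping torus $(F\times\R)/\Z$. Here $F$ is a block without corners, and the generator acts by $(x,s)\mapsto(gx,s+h)$, where $h>0$ and $g$ is an isometry with $g^6=1$. This property survives doubling along the boundary and changing the lengths of the collars.

We recall some standard facts about torus knots \cite{BZ}. Let $a,b$ be distinct primes. The exterior of the $(a,b)$ torus knot is the mapping torus of a diffeomorphism $g$ of order $ab$ of a surface $F$ with connected boundary. The quotient $F/g$ is a disc with cone points of orders $a$ and $b$. On the boundary, the orbits of the suspension flow represent $ab\,\mu\pm\lambda$, where $\mu$ is the meridian and $\lambda$ is the null-homologous longitude. The Alexander polynomial is the cyclotomic polynomial $\Phi_{ab}$.

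Let $E(a,b)$ be the exterior of the connected sum of this knot with its mirror image. This knot is again fibred. Hence the infinite cyclic cover $\widetilde E(a,b)$ has reduced homology only in degree one. That group is free abelian, and the deck transformation acts on it with characteristic polynomial $\Phi_{ab}^2$.

\begin{lemma}\label{knot}
For any $u,v>0$, the manifold $E(a,b)$ is a block whose boundary is the Riemannian product of a meridian of length $u$ and a longitude of length $v$. Moreover, $E(2,3)$ is cut by two tori into periodic blocks.
\end{lemma}

\begin{proof}
Put $n=ab$. Lift to $F$ a hyperbolic metric with geodesic boundary on the orbifold $F/g$. Flatten the collar as in Lemma \ref{surfaces}(1), and rescale so that $\partial F$ has length $u\sqrt n$. Form the mapping torus $E_0$ with $h=u\sqrt{(n-1)/n}$. The boundary of $E_0$ is the quotient of $\R^2$ by the lattice spanned by
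$$\lambda=(u\sqrt n,\,0),\qquad \mu=(u/\sqrt n,\,h).$$
Indeed, with suitable orientations the orbit $(0,nh)$ equals $n\mu-\lambda$. We have $|\mu|=u$, $\langle\lambda-\mu,\mu\rangle=0$ and $|\lambda-\mu|=u\sqrt{n-1}$.

Take $P$ with boundary lengths $u\sqrt{n-1}$, $u\sqrt{n-1}$ and $v$, and orient the circles so that $c_1+c_2+c_3=0$ in homology. Let $S^1$ have length $u$. Glue a copy of $E_0$ to $P\times S^1$ along $c_1\times S^1$, by the isometry with $\mu\mapsto S^1$ and $\lambda-\mu\mapsto c_1$. Glue a second copy along $c_2\times S^1$, with $\mu\mapsto S^1$ and $\lambda-\mu\mapsto-c_2$. This is the usual decomposition of the exterior of the connected sum, and $S^1$ is its meridian. In its homology $c_1=-\mu$ and $c_2=\mu$. Thus $c_3$ is the longitude. When $n=6$ all three pieces are periodic.
\end{proof}

We can now build the acyclic block on which everything else rests. Let $P$ have all boundary lengths equal to $1$. The block $P\times P$ has two facets, $\partial P\times P$ and $P\times\partial P$, which meet in the nine tori $c_i\times c_j$. Truncate along the four tori with $i,j\le2$. To each new facet $c_i\times c_j\times[0,\epsilon]$ glue a copy of $E(2,3)\times[0,\epsilon]$, with $u=v=1$. Choose the isometries of the tori so that the longitude becomes
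\begin{equation}\label{slopes}
c_i\times\mathrm{pt}\quad\text{if }i=j,\qquad\qquad \mathrm{pt}\times c_j\quad\text{if }i\ne j.
\end{equation}
Let $V$ denote the result.

\begin{proposition}\label{V}
The $4$-manifold $V$ is an acyclic block with two facets. These meet in the five tori $c_i\times c_j$ with $i=3$ or $j=3$, and each of them is cut by tori into periodic blocks.
\end{proposition}

\begin{proof}
By Lemma \ref{glue}, the two ends of each $E(2,3)\times[0,\epsilon]$ continue the two old facets. So these facets consist of products of a circle with a pair of pants, and of copies of $E(2,3)$. Lemma \ref{knot} gives the claim about periodic blocks.

Up to homotopy, $V$ is $P\times P$ with four knot exteriors attached along their boundaries. Hence $H_*(V,P\times P)$ is $\Z^4$ in degrees $2$ and $3$, and is zero in other degrees. In degree $3$ the connecting homomorphism sends the fundamental classes of the exteriors to the classes $\pm c_i\times c_j$ with $i,j\le2$. These form a basis of $H_2(P\times P)$. In degree $2$ it sends the Seifert surfaces to the four curves \eqref{slopes}, which form a basis of $H_1(P\times P)$. Therefore $V$ is acyclic.
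\end{proof}


\section{Polyhedral products of blocks}
\label{Polyhedral}

We only use polyhedral products over the flag complex consisting of two points, although we iterate them. For CW-pairs $(X_1,A_1)$ and $(X_2,A_2)$ this is the space
$$Z(X_1,A_1;X_2,A_2)=(X_1\times A_2)\cup_{A_1\times A_2}(A_1\times X_2)\subset X_1\times X_2.$$
The first lemma is a homological version of the invariance principle of \cite{IKL}.

\begin{lemma}\label{invariance}
Let $(X_2,A_2)\to(X_2',A_2')$ be a map of pairs, where $X_2,A_2$ are acyclic and $X_2',A_2'$ are contractible. Then for any pair $(X_1,A_1)$ the induced map
$$Z(X_1,A_1;X_2,A_2)\to Z(X_1,A_1;X_2',A_2')$$
is acyclic.
\end{lemma}

\begin{proof}
By the K\"unneth formula, the maps on $X_1\times A_2$, $A_1\times X_2$ and $A_1\times A_2$ are acyclic. Now compare the Mayer--Vietoris sequences with local coefficients.
\end{proof}

\begin{lemma}\label{product}
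Let $Q$ and $R$ be blocks with facets indexed by $\{0\}\sqcup I$ and $\{0\}\sqcup J$ respectively. Then $Z(Q,Q_0;R,R_0)$ is a block of dimension $\dim Q+\dim R-1$, with facets indexed by $I\sqcup J$.
\end{lemma}

\begin{proof}
Both $Q\times R_0$ and $Q_0\times R$ are blocks indexed by $\{0\}\sqcup I\sqcup J$, and both have $Q_0\times R_0$ as the facet with index $0$. Apply Lemma \ref{glue}.
\end{proof}

\begin{remark}
A facet of a block is aspherical and $\pi_1$-injective, so its inclusion has homotopy discrete fibres. By \cite[Proposition 3.4]{IKL}, the homotopy fibre of $Z(Q,Q_0;R,R_0)\to Q\times R$ is then a join of two discrete sets, that is, a graph. Lemma \ref{product} is the metric counterpart of this reason for asphericity.
\end{remark}

\begin{lemma}\label{range}
Let $A$ be a compact acyclic manifold of dimension $a$, and let $(Q,Q_0)$ be a CW-pair. Then the projection $Z(Q,Q_0;A,\partial A)\to Q$ induces an isomorphism on $H_j(-;\LL)$ for $j\le a-2$ and every local coefficient system $\LL$ on $Q$.
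\end{lemma}

\begin{proof}
By duality, $H_*(A,\partial A)$ is $\Z$ concentrated in degree $a$. Hence the pair
$$\bigl(Q\times A,\,Z(Q,Q_0;A,\partial A)\bigr)=(Q,Q_0)\times(A,\partial A)$$
has no homology with coefficients in $\LL$ below degree $a$. The projection $Q\times A\to Q$ is acyclic, and the lemma follows.
\end{proof}


\section{Removing corners}
\label{Discs}

Straightening a right-angled corner of a surface requires positive curvature. By Lemma \ref{surfaces}(3) this can be avoided at the price of making a hole. The hole cannot be filled by a nonpositively curved disc with geodesic boundary. After taking the product with a suitable block, however, it can be filled by something with the right homology.

\begin{definition}\label{disc}
A \emph{disc over} a block $Y$ is a block $D$ which has the product block $Y\times S^1$ as a facet, together with a map $r\colon D\to Y$ that extends the projection and is a homology isomorphism. The disc is \emph{proper} if $Y$ is closed and $\partial D=Y\times S^1$.
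\end{definition}

Let $Q$ be a block, let $C=Q_1\cap Q_2$, and let $D$ be a disc over $C$. Suppose that the other facets of $D$ are indexed so that $D_i$ meets $C\times S^1$ in $(C\cap Q_i)\times S^1$. Indices which do not occur in $Q$ are allowed, and the indices $1,2$ are not used.

Rescale $\Omega$ so that its boundary circle has the same length as $S^1$, and let $\epsilon$ be the length of its sides. After lengthening two collars of $Q$, we may assume that $C$ has a product neighbourhood $C\times[0,2\epsilon)^2$. Identify $J_1\cup J_2$ with $\Lambda'$ and define
$$Q^D=Q^-\cup_{C\times\Lambda'}(C\times\Omega)\cup_{C\times S^1}D.$$

\begin{lemma}\label{round}
The manifold $Q^D$ is a block, in which $Q_1$ and $Q_2$ are replaced by the single facet
$$\bigl((Q_1\cup Q_2)\cap Q^-\bigr)\cup(C\times J_0).$$
Moreover, $H_*(Q^D)\cong H_*(Q)$.
\end{lemma}

\begin{proof}
As in Lemma \ref{truncate}, the angles add up to $2\pi$ at $(\epsilon,\epsilon)$ and to $\pi$ at the ends of $\Lambda'$. So the two axes are now joined by $J_0$, with no corner. Attaching $D$ is an instance of Lemma \ref{glue}.

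The space $(C\times\Omega)\cup D$ deformation retracts onto $D$. Hence its map to $C$, given by the projection and by $r$, is a homology isomorphism. It follows that the inclusion of $C\times\Lambda'$ into this space is a homology isomorphism. By excision, so is $Q^-\to Q^D$. Finally, $Q^-\simeq Q$.
\end{proof}

\subsection{Merging facets}

For the first part of Theorem \ref{main} we are free to create new facets, and one disc is enough.

\begin{lemma}\label{acyclic disc}
There is a disc $D$ over a rectangle $Y$. In particular, $D$ is acyclic.
\end{lemma}

\begin{proof}
The product $P\times c_3$ is a component of a facet of $V$. Glue $P\times\Omega$ to it, with $\Omega$ suitably rescaled. This does not change the homotopy type. The new block has $c_3\times J_0$ as a component of a codimension two face. Truncate along this component. The result $D$ is acyclic and has the facet $c_3\times Y$, where $Y=J_0\times[0,\epsilon]$. Since $Y$ is a rectangle, the projection onto $Y$ extends over $D$.
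\end{proof}

\begin{proposition}\label{merge}
Let $Q_1,\dots,Q_m$ be some of the facets of a block $Q$, where $m\ge2$. Then there is a block $Q'$ having facets $Q'_2,\dots,Q'_m$, among others, and an acyclic map
$$Q_2'\cup\dots\cup Q'_m\to Q_1\cup\dots\cup Q_m.$$
\end{proposition}

\begin{proof}
Let $C=Q_1\cap Q_2$, and let $D$ and $Y$ be as in Lemma \ref{acyclic disc}. Index the facets of $Y$ by the facets of $D$ which cut them out. Then $C\times D$ is a disc over the face $C\times Y$ of $Q\times Y$, indexed as Lemma \ref{round} requires. That lemma gives a block
$$Q'=(Q^-\times Y)\cup(C\times\Theta),\qquad\text{where }\Theta=(Y\times\Omega)\cup_{Y\times S^1}D.$$
Let $Q_2'$ be the merged facet. For $i\ge3$ let $Q'_i$ be the facet with index $i$, that is, $((Q_i\cap Q^-)\times Y)\cup((C\cap Q_i)\times\Theta)$.

Note that $\Theta$ is acyclic. Choose a map $\theta\colon\Theta\to\square$ which is the projection onto $\Lambda'$ on $Y\times(J_1\cup J_2)$, and which carries $Y\times J_0$ into $\Lambda$. The projection $Q^-\times Y\to Q^-$ and the map $1\times\theta$ together define $f\colon Q'\to Q$.

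Write $R=Q_1\cup\dots\cup Q_m$ and $R'=Q'_2\cup\dots\cup Q_m'$. Put $R^-=R\cap Q^-$, $R_0=R\cap(C\times\Lambda')$ and $C'=C\cap(Q_3\cup\dots\cup Q_m)$. Then
\begin{align*}
R&=R^-\cup_{R_0}Z(C,C';\square,\Lambda),\\
R'&=(R^-\times Y)\cup_{R_0\times Y}Z(C,C';\Theta,Y\times J_0).
\end{align*}
The map $f$ respects these decompositions. It is a homotopy equivalence on $R^-\times Y$ and on $R_0\times Y$, and it is acyclic on the polyhedral product by Lemma \ref{invariance}. By the Mayer--Vietoris sequence, $f\colon R'\to R$ is acyclic.
\end{proof}

\subsection{Proper discs}

To obtain closed manifolds we need discs which create no new facets.

\begin{lemma}\label{periodic}
Every closed periodic block $Y$ has a proper disc, in which the circle $S^1$ has any prescribed length.
\end{lemma}

\begin{proof}
We may treat the components separately, so let $Y=(F\times\R)/\Z$ with $g$ and $h$ as in the definition. Give $E=E(5,7)$ the metric of Lemma \ref{knot}, with $u=h$ and with $v$ the prescribed length. The deck transformation $t$ of $\widetilde E$ acts on $\partial\widetilde E=\R\times S^1$ as translation by $h$. Define
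$$D=(F\times\widetilde E)/\Z,$$
where the generator acts by $g\times t$. This is a block with boundary $Y\times S^1$. The projection of $\partial E$ onto the meridian extends over $E$, because the longitude is null-homologous. Its lift $\widetilde E\to\R$ induces a map $r\colon D\to Y$ extending the projection.

It remains to prove that $H_*(D,Y\times\mathrm{pt})=0$. By the relative Wang sequence, it suffices to show that $g_*\otimes t_*-1$ is invertible on $H_*(F)\otimes H_1(\widetilde E)$. This operator divides
$$(g_*\otimes t_*)^6-1=1\otimes(t_*^6-1).$$
Taking sixth powers permutes the primitive $35$-th roots of unity. Hence the determinant of $t_*^6-1$ on $H_1(\widetilde E)$ is $\Phi_{35}(1)^2=1$, and the operator is invertible.
\end{proof}

A homology $3$-sphere does not fibre over the circle, so Lemma \ref{periodic} cannot be applied to it. The next block allows us to apply the lemma to its pieces separately. Topologically, it is the exterior of two hooked arcs in $D^2\times[0,1]$.

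\begin{lemma}\label{clasp}
There is a $3$-dimensional block $B$ with five facets $\Sigma_0,\Sigma_1,H,H_0,H_1$ and the following properties.
\begin{enumerate}
\item The facets $\Sigma_0$ and $\Sigma_1$ are disjoint. The facets $H$, $H_0$ and $H_1$ are pairwise disjoint, and each is a Riemannian product of a circle and an interval.
\item The facet $H$ has one boundary circle on each $\Sigma_k$. The facet $H_k$ has both boundary circles on $\Sigma_k$.
\item Attach a copy of $D^2\times[0,1]$ along each of $H_0$ and $H_1$. Then $B$ and $\Sigma_k$ become contractible spaces $B^+$ and $\Sigma_k^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the flat block $M=[-1,1]\times(\R/4\Z)\times[-1,1]$ and its isometries
$$s_0(x,y,z)=(x,\,2-y,\,-z),\qquad s_1(x,y,z)=(-x,\,-y,\,z).$$
They generate a group $G\cong(\Z/2)^2$, and $s_0s_1$ has no fixed points. The fixed set of $s_0$ consists of the two segments $\{z=0,\ y=\pm1\}$, which are exchanged by $s_1$. The fixed set of $s_1$ consists of the two segments $\{x=0,\ y\in\{0,2\}\}$, which are exchanged by $s_0$.

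The four segments have disjoint neighbourhoods, each a product of the segment with a Euclidean disc. Replace these discs, equivariantly, by the annulus of Lemma \ref{surfaces}(4). Then $G$ acts freely, and the quotient is a block. Let $\Sigma_0$ and $\Sigma_1$ be the images of $\{x=\pm1\}$ and $\{z=\pm1\}$. The segments fixed by $s_k$ give a single cylinder $H_k$, with both ends on $\Sigma_k$. The four circles $\{x=\pm1,\ z=\pm1\}$ are permuted simply transitively by $G$, so $\Sigma_0\cap\Sigma_1$ is one circle. Truncate along it, and let $H$ be the new facet. This defines $B$, and (1) and (2) hold.

The space $B^+$ is homeomorphic to $M/G$, which deformation retracts onto the interval $(\R/4\Z)/G$. Similarly, $\Sigma_k^+$ is the quotient of an annulus by $s_k$, and deformation retracts onto the interval $(\R/4\Z)/s_k$. This proves (3).
\end{proof}

\begin{proposition}\label{homology sphere disc}
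Let $N$ be a closed block with the homology of $S^3$, which is cut by finitely many disjoint tori into periodic blocks. Then $N$ has a proper disc.
\end{proposition}

\begin{proof}
Let $T$ be the union of the tori. Each torus separates $N$, so the dual graph of the decomposition is a tree. Colour its vertices alternately by $0$ and $1$. For small $\ell$ we obtain
$$N=Y_0\cup(T\times[0,\ell])\cup Y_1,$$
where $Y_0$ and $Y_1$ are periodic blocks with boundary $T$. Rescale $B$ so that $H=S^1\times[0,\ell]$, and write $H_k=S^1\times[0,\ell_k]$. By Lemma \ref{glue},
$$D^\circ=(Y_0\times\Sigma_0)\cup_{T\times\Sigma_0}(T\times B)\cup_{T\times\Sigma_1}(Y_1\times\Sigma_1)$$
is a block without corners. By Lemma \ref{clasp}(2), its boundary is the disjoint union of the Riemannian products $N\times S^1$, $N_0\times S^1$ and $N_1\times S^1$, where
$$N_k=Y_k\cup(T\times[0,\ell_k])\cup Y_k.$$
The double $N_k$ is a closed periodic block. So Lemma \ref{periodic} gives a proper disc $D_k$ over $N_k$ with the appropriate circle length. Then $D=D^\circ\cup D_0\cup D_1$ is a block with boundary $N\times S^1$.

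To construct $r$, compare $D$ with the space
$$D^+=D^\circ\cup(N_0\times D^2)\cup(N_1\times D^2)=(Y_0\times\Sigma_0^+)\cup(T\times B^+)\cup(Y_1\times\Sigma_1^+).$$
The map $D_k\to N_k$, together with any extension $D_k\to D^2$ of the projection $\partial D_k\to S^1$, gives a homology isomorphism $D_k\to N_k\times D^2$ which is the identity on the boundary. Hence there is a homology isomorphism $D\to D^+$ which is the identity on $D^\circ$.

Now choose a map $B^+\to[0,\ell]$ which equals $0$ on $\Sigma_0^+$, equals $\ell$ on $\Sigma_1^+$, and is the projection on $H$. Together with the projections onto $Y_0$ and $Y_1$, it defines a map $D^+\to N$ extending the projection of $N\times S^1$. This map is a homology isomorphism, by Lemma \ref{clasp}(3) and the Mayer--Vietoris sequence. The composite $D\to D^+\to N$ is the required map $r$.
\end{proof}

Recall that if $A$ is a compact acyclic manifold of dimension $a$, then $\partial A$ has the homology of $S^{a-1}$ by Lefschetz duality. By the Mayer--Vietoris sequence, the double of $A$ then has the homology of $S^a$.

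\begin{proposition}\label{WU}
\begin{enumerate}
\item There is an acyclic $4$-dimensional block $W$ with one facet.
\item There is an acyclic $5$-dimensional block $U$ with two facets $U_0$ and $U_1$, such that $U_0$ is acyclic.
\end{enumerate}
\end{proposition}

\begin{proof}
The two facets of $V$ meet in five tori, each a Riemannian product of circles. Their union is periodic, so it has a proper disc $D$ by Lemma \ref{periodic}. By Lemma \ref{round} and Proposition \ref{V}, $W=V^D$ is an acyclic block with one facet. This proves (1).

The boundary $N=\partial W$ is a homology $3$-sphere. It is obtained from the two facets of $V$ by changing the lengths of collars and gluing along tori. So it is cut by tori into periodic blocks, and it has a proper disc $D'$ by Proposition \ref{homology sphere disc}.

The block $W\times[0,1]$ has the three facets $W\times\{0\}$, $N\times[0,1]$ and $W\times\{1\}$. Apply Lemma \ref{round} to the last two, which meet in $N\times\{1\}$, using the disc $D'$. The result $U$ is acyclic and has two facets. One of them is $W\times\{0\}$, possibly with a longer collar, and we call it $U_0$. This proves (2).
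\end{proof}


\section{Proofs of the main theorems}
\label{Main}

We begin with a stronger form of Theorem \ref{spheres}, which is also needed for Theorem \ref{main}.

\begin{theorem}\label{balls}
For every $a\ge4$ with $a\equiv0$ or $1\pmod4$ there is a compact acyclic Riemannian $a$-manifold $A^a$ of nonpositive curvature, whose boundary is totally geodesic and has a product collar. Consequently, closed nonpositively curved integral homology $n$-spheres exist for all $n\ge3$ with $n\not\equiv2\pmod4$.
\end{theorem}

\begin{proof}
Put $A^1=[0,1]$ and $A^4=W$. Both are acyclic blocks with one facet. Given such a block $A^a$, define
$$A^{a+4}=Z(A^a,\partial A^a;U,U_0).$$
By Lemma \ref{product}, this is a block of dimension $a+4$ with one facet, which comes from $U_1$. Apply Lemma \ref{invariance} to the map $(U,U_0)\to(\mathrm{pt},\mathrm{pt})$. It shows that the projection $A^{a+4}\to A^a$ is acyclic. So $A^{a+4}$ is acyclic, and the first claim follows by induction.

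Let $k\ge1$. The boundary of $A^{4k}$, the double of $A^{4k}$ and the double of $A^{4k+1}$ are closed blocks. They are homology spheres of dimensions $4k-1$, $4k$ and $4k+1$ respectively.
\end{proof}

In view of Lemma \ref{glue}(2), the following statement implies Theorem \ref{main}.

\begin{theorem}\label{main rephrase}
Let $X$ be a finite connected CW-complex.
\begin{enumerate}
\item There is a block $Q$ and an acyclic map $Q\to X$.
\item For every $d\ge0$ there is a closed connected block $M$ and a map $M\to X$ which induces an isomorphism on $H_j(-;\LL)$ for all $j\le d$ and all local coefficient systems $\LL$ on $X$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Corollary \ref{nerve}, $X$ is homotopy equivalent to a union of $m$ facets of some block. Apply Proposition \ref{merge} $m-1$ times. This gives an acyclic map to $X$ from a single facet $Q$ of another block. A facet is itself a block, so (1) follows.

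For (2), choose $A=A^a$ from Theorem \ref{balls} with $a\ge d+2$. If $Q$ has a facet $Q_0$, replace $Q$ by $Z(Q,Q_0;A,\partial A)$. By Lemma \ref{product}, this is a block with one facet fewer. By Lemma \ref{range}, its projection to $Q$ induces an isomorphism in degrees at most $d$, for all local coefficient systems. After finitely many such steps we reach a block $M$ with no facets, that is, a closed nonpositively curved manifold. The composite $M\to Q\to X$ has the required property, and $M$ is connected because $H_0(M)\cong H_0(X)$.
\end{proof}


\section{Fundamental groups}
\label{Groups}

We restate Theorem \ref{application} in a slightly more precise form.

\begin{theorem}\label{groups}
Let $d\ge1$, and let $G$ be a group which has a classifying space with finite $(d+1)$-skeleton. Then there is a closed nonpositively curved Riemannian manifold $M$ and a surjection $\pi_1(M)\to G$ which induces an isomorphism on $H_j(-;\LL)$ for all $j\le d$ and all $G$-modules $\LL$. Its kernel $K$ satisfies $H_j(K)=0$ for $1\le j\le d$.
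\end{theorem}

\begin{proof}
Apply Theorem \ref{main}(2) to the finite $(d+1)$-skeleton $X$ of the classifying space. The manifold $M$ is aspherical by the Cartan--Hadamard theorem, and $H_j(X;\LL)=H_j(G;\LL)$ for $j\le d$. This gives the isomorphisms. Now take $\LL=\Z G$. In degree zero we see that $\pi_1(M)\to G$ is onto. Then Shapiro's lemma gives
$$H_j(K)\cong H_j(\pi_1(M);\Z G)\cong H_j(G;\Z G)=0$$
for $1\le j\le d$.
\end{proof}

For $d=1$ this says that every finitely presented group is the quotient, by a perfect normal subgroup, of the fundamental group of a closed nonpositively curved Riemannian manifold.


\end{document}
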